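\documentclass{amsart}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vc}{\mathbf{c}}
\newcommand{\ve}{\mathbf{e}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vC}{\mathbf{C}}
\newcommand{\vT}{\mathbf{T}}
\newcommand{\vV}{\mathbf{V}}
\newcommand{\vphi}{\boldsymbol{\phi}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Uniqueness of Tangent Flows for Curve Shortening in $\R^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

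\begin{abstract}
  We prove that every tangent flow of a closed immersed curve evolving by Curve
  Shortening, in $\R^n$ or in a compact Riemannian manifold, is unique.  No
  assumption is made on the type of the singularity or on multiplicities.  The
  same holds for the blow-down of an ancient solution in $\R^n$ with finite
  entropy.  The proof rests on a sharp logarithmic \L ojasiewicz inequality for
  the Gaussian length, which we derive from an almost conserved angular
  momentum.  We also find that at any Type~II singularity in $\R^n$ the
  curvature grows, along a sequence of times, at least as fast as at the cusp of
  Angenent and Vel\'azquez.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:introduction}

Curve Shortening moves an immersed curve in $\R^n$ with velocity equal to its
curvature vector,
\begin{equation}
  \vc_t = \vc_{ss},
  \label{eq:CS}
\end{equation}
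$s$ being arc length.  A closed curve becomes singular at a finite time $T$,
where its curvature blows up \cite{AG}.  To examine the solution near a point
$\vx_0$ one passes to
\begin{equation}
  \vC(\cdot,\tau) = \frac{\vc(\cdot,t)-\vx_0}{\sqrt{T-t}},
  \qquad \tau = \log\frac1{T-t}.
  \label{eq:rescaled}
\end{equation}
By Huisken's monotonicity formula \cite{Huisken, Ilmanen} the length measures of
these curves converge along suitable sequences $\tau_j\to\infty$.  The limits
generate homothetically shrinking solutions, called \emph{tangent flows}.
Whether the limit can depend on the sequence is one of the basic questions about
mean curvature flow.  For curves there are two kinds of limit.

\begin{description}
\item[Closed shrinkers] These are the circles of radius $\sqrt2$ centered at the
  origin and the closed Abresch--Langer curves \cite{AL}, possibly multiply
  covered.  They are planar, and they describe Type~I singularities, where the
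  curvature is $\cO((T-t)^{-1/2})$.
\item[Sums of lines] These are finite sums of lines through the origin, with
  repetitions allowed.  They describe all other singularities.  The lines are
  joined by tips which are invisible in the limit, because they escape to
  infinity in the scale \eqref{eq:rescaled}.  The tips keep pulling on the
  lines, and it is conceivable that the lines turn forever.
\end{description}

Following Simon's method \cite{Simon}, uniqueness has been proved for compact
embedded shrinkers by Schulze \cite{Schulze}, for cylinders by Colding and
Minicozzi \cite{CM15, CM23}, and for asymptotically conical shrinkers by Chodosh
and Schulze \cite{CS}.  Lotay, Schulze and Sz\'ekelyhidi \cite{LSS} treated
transverse pairs of Lagrangian planes, and a recent preprint \cite{OpenAI} covers
the first singular time of closed embedded surfaces in $\R^3$.  In all these
results the limit has multiplicity one.  For curves, higher multiplicity cannot
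be avoided.  It already occurs when a small loop of a plane curve contracts to a
cusp \cite{Angenent, AV}.  Altschuler \cite{Altschuler} showed that the tips of
space curves are asymptotically planar Grim Reapers, but this does not fix their
direction.  The closest results we know are those of Sun \cite{Sun}, who proves
uniqueness for curves with a one-to-one convex projection as a step towards
excluding Type~II singularities for them, and of Choi, Seo, Su and Zhao
\cite{CSSZ}, who prove uniqueness of the blow-down for embedded ancient plane
curves with finite entropy.  To our knowledge the problem for general curves in
$\R^n$ has remained open.

Our starting point is an idea of Altschuler, Altschuler, Angenent and Wu
\cite[\S8]{Zoo}.  On a soliton that shrinks while rotating with an antisymmetric
matrix $\cA$, they found that the quantity
$e^{-\|\vC\|^2/4}\langle\vC_s,\cA\vC\rangle$ is monotone, and they used this
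``almost Lyapunov function'' to analyze the ends of the soliton.  We apply it
to curves that are not solitons, and for all $\cA$ at once.  It then becomes a
bivector whose total variation along the curve is bounded by the failure of the
shrinker equation.  This one estimate ties the distant tips to the center.

\subsection*{Summary of main results}
In Theorem~\ref{thm:uniqueness} we show that for every closed solution of
\eqref{eq:CS} and every $\vx_0$ the curves \eqref{eq:rescaled} converge as
$\tau\to\infty$.  Thus \emph{the tangent flow is always unique}.  The rate of
convergence is $\cO(1/\log\tau)$.  A bounded forcing term is allowed, so the
theorem also holds in compact Riemannian manifolds.
Theorem~\ref{thm:ancient} gives uniqueness of the blow-down for ancient
solutions with finite entropy, compact or not, in any codimension.

Both theorems come from an inequality for a single curve.  Let $F$ be its
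Gaussian length, and let $\eps$ be the $L^2$ norm of the gradient of $F$.  For
curves with bounded length ratios, Theorem~\ref{thm:loj} provides a finite set
$\cF$ such that
\[
  \dist(F,\cF)\le \frac{C\eps}{\log^2\eps}.
\]
The usual \L ojasiewicz inequality would have $\eps^{1+\vartheta}$ on the right.
That is false here, and in fact our bound is optimal (Lemma~\ref{lem:sharp}).  It
is only just strong enough: the convergence proof needs a power of the
logarithm greater than one.

We introduce the angular momentum in \S\ref{sec:momentum}.  In
\S\ref{sec:small-momentum} we estimate $F$ when the angular momentum is small.
In \S\ref{sec:closed} we show that the angular momentum is either $\cO(\eps)$ or
bounded from below, since in between the curve cannot close up.  The second case
is compact and is handled by classical means.

In \S\ref{sec:type-II} we find a gap in the possible blow-up rates.  Every
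singularity of \eqref{eq:CS} is either of Type~I, or satisfies
\begin{equation}
  \limsup_{t\nearrow T}\;
  \sqrt{\frac{T-t}{\log\log\frac1{T-t}}}\;\max\|\vc_{ss}(\cdot,t)\| \ge 1
  \label{eq:gap}
\end{equation}
(Theorem~\ref{thm:gap}).  For the cusps analyzed by Angenent and Vel\'azquez
\cite{AV} this quantity tends to $1$, so the constant cannot be improved.

Our arguments concern smooth curves up to their singular time.  They do not
cover networks or general Brakke flows.

\section{The angular momentum of an almost shrinking curve}
\label{sec:momentum}

\subsection{Notation}
A \emph{curve} is a smooth immersion $\vC$ of a circle or of the whole line
$\R$, parametrized by arc length.  We write
\[
  \vT=\vC_s,\qquad r=\|\vC\|,\qquad \rho=e^{-r^2/4},\qquad
  \vC^\perp=\vC-\langle\vC,\vT\rangle\vT ,
\]
and
\[
  \vphi=\vT_s+\tfrac12\vC^\perp,\qquad
  F=\int\rho\,ds,\qquad
  \eps^2=\int\|\vphi\|^2\rho\,ds .
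\]
Shrinkers are the curves with $\vphi=0$.  A line through the origin has
$F=2\sqrt\pi$.

Throughout \S\S\ref{sec:momentum}--\ref{sec:loj} we assume that $\eps<\infty$
and that
\begin{equation}
  \text{length}\,\{r\le R\}\le\Lambda R \quad\text{for all } R\ge1 .
  \label{eq:length}
\end{equation}
Constants, including those implied by $\cO(\cdot)$, depend only on $\Lambda$ and
$n$.  By \eqref{eq:length}, $r\to\infty$ along both ends of a curve that is not
closed.  Summing over dyadic shells we also get
\begin{equation}
  \int(1+r^2)\rho\,ds\le C,\qquad
  \int_{r\ge R}r^{-p}\,ds\le CR^{1-p}\qquad(R\ge1,\ p\ge2).
  \label{eq:moments}
\end{equation}

\subsection{An almost conservation law}
The \emph{angular momentum} of the curve is the bivector
\[
  \vV=\rho\;\vC\wedge\vT,\qquad v=\|\vV\|=\rho\,\|\vC^\perp\| .
\]

\begin{lemma}\label{lem:V}
  One has $\vV_s=\rho\;\vC\wedge\vphi$.  Hence there is a $C_1\ge1$ with
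  \begin{equation}
    \int\|\vV_s\|\,ds\le\int r\rho\,\|\vphi\|\,ds\le C_1\eps .
    \label{eq:variation}
  \end{equation}
\end{lemma}
\begin{proof}
  We have $\rho_s=-\frac12\langle\vC,\vT\rangle\rho$ and
  $\vC\wedge\vT_s=\vC\wedge\vphi+\frac12\langle\vC,\vT\rangle\,\vC\wedge\vT$.  In
  $\vV_s$ the two terms containing $\langle\vC,\vT\rangle$ cancel.  The estimate
  follows from Cauchy's inequality and \eqref{eq:moments}.
\end{proof}

For plane shrinkers $v$ is the first integral of Abresch and Langer.  For a
rotating shrinker $\vphi$ is the normal part of $\cA\vC$, and pairing the lemma
with $\cA$ gives the monotonicity formula of \cite{Zoo}.

\subsection{The angle with the radial direction}
Where $r>0$, let $\psi\in[0,\pi]$ be the angle between $\vC$ and $\vT$.  It is a
locally Lipschitz function of $s$, and
\begin{equation}
  r_s=\cos\psi,\qquad v=r\rho\sin\psi,\qquad
  \|\vT_s\|\le\|\vphi\|+\tfrac12 r\sin\psi .
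  \label{eq:psi-def}
\end{equation}

\begin{lemma}\label{lem:psi}
  Where $r>0$ one has
  \begin{equation}
    r_{ss}=\Bigl(\frac1r-\frac r2\Bigr)\sin^2\psi
    +\frac{\langle\vphi,\vC^\perp\rangle}{r},
    \label{eq:rss}
  \end{equation}
  and $|\psi_s-(r/2-1/r)\sin\psi|\le\|\vphi\|$ almost everywhere.  In particular,
  \begin{equation}
    \tfrac14 r\sin\psi\le\psi_s+\|\vphi\|
    \quad\text{almost everywhere on }\{r\ge2\}.
    \label{eq:turning}
  \end{equation}
\end{lemma}
\begin{proof}
  Differentiating $rr_s=\langle\vC,\vT\rangle$ gives
  $rr_{ss}=\sin^2\psi+\langle\vC^\perp,\vT_s\rangle$, which is \eqref{eq:rss}.
  Where $\sin\psi>0$ we divide \eqref{eq:rss} by $-\sin\psi$ and use
  $\|\vC^\perp\|=r\sin\psi$.  On the set where $\sin\psi=0$ we have $\psi_s=0$
  almost everywhere.
\end{proof}

\subsection{Passages near the origin}
It is convenient to set
\[
  \eta=\max\{\eps,\ \sup v\}.
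\]
If $\eta$ is small, then in a large ball the curve is a union of almost straight
diameters.

\begin{lemma}\label{lem:passages}
  There is a $\sigma_0>0$ with the following property.  Let $R\ge1$, and assume
  that $\sigma=\eta Re^{R^2/4}\le\sigma_0$.  Then $\{r<R\}$ has at most $\Lambda$
  components.  The closure of each is an arc that comes within $\sigma$ of the
  origin and crosses every sphere with radius in $[\frac12,R]$ exactly twice,
  transversally.  For each such arc there is a unit vector $\ve$ such that on the
  arc
  \[
    \|\vT-\ve\|\le C\sigma,\qquad
    \|\vC-\langle\vC,\ve\rangle\ve\|\le C(1+r)\sigma .
  \]
\end{lemma}
\begin{proof}
  On $\{r\le R\}$ we have $\|\vC^\perp\|=v/\rho\le\sigma/R$, and so
  \[
    \int_{r\le R}\|\vT_s\|\,ds
    \le\eps\, e^{R^2/8}\sqrt{\Lambda R}+\tfrac12\Lambda\sigma\le C\sigma .
  \]
  A closed curve has total curvature at least $2\pi$ by Fenchel's theorem.  For
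  small $\sigma_0<\frac12$ the components are therefore arcs ending on the sphere
  $r=R$.  At a critical point of $r^2$ in $\{r\le R\}$ one has
  $r=\|\vC^\perp\|\le\sigma$.  This gives the statements about the origin and
  about the crossings.  Each arc has length at least $2(R-\sigma)\ge R$, so there
  are at most $\Lambda$ of them.  Finally, let $\ve$ be any value of $\vT$ on the
  arc.  Then $\|\vT-\ve\|\le C\sigma$, and $\vC-\langle\vC,\ve\rangle\ve$ differs
  from $\vC^\perp$ by at most $2r\|\vT-\ve\|$.
\end{proof}

We fix $\eta_0\le e^{-8}$ so small that the lemma applies with $R=3$ whenever
$\eta\le\eta_0$.  In that case we call the components of $\{r<3\}$
\emph{passages}, and we denote their number by $m$.

\section{The Gaussian length when the angular momentum is small}
\label{sec:small-momentum}

In this section we compare $F$ with the Gaussian length of $m$ lines.  The
difference is measured by
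\[
  I=\int_{r\ge1}\frac{\rho\sin^2\psi}{r^2}\,ds .
\]

\begin{lemma}\label{lem:F-and-I}
  If $\eta\le\eta_0$, then
  \[
    \tfrac13 I-C\eta^2\le F-2\sqrt\pi\,m\le 5I+C\eta^2 .
  \]
\end{lemma}
\begin{proof}
  Let $G(r)=\int_r^\infty e^{-y^2/4}dy$, so that $G(0)=\sqrt\pi$.

  On a passage put $y=\langle\vC,\ve\rangle$.  By Lemma~\ref{lem:passages} we
  have $y_s=1-\frac12\|\vT-\ve\|^2=1+\cO(\eta^2)$ and $r^2=y^2+\cO(\eta^2)$.
  Hence
  \begin{equation}
    \int_{r\le1}\rho\,ds=2m\bigl(G(0)-G(1)\bigr)+\cO(\eta^2).
    \label{eq:inner}
  \end{equation}

  On $\{r\ge1\}$ we use $G'=-\rho$ and \eqref{eq:rss} to write
  \begin{equation}
    \rho=-\bigl(G(r)r_s\bigr)_s+q(r)\sin^2\psi
    +\frac{G(r)}r\langle\vphi,\vC^\perp\rangle,
    \qquad q=\rho-\frac{rG}2+\frac Gr .
    \label{eq:calibration}
  \end{equation}
  The standard bounds $2r\rho/(r^2+2)\le G\le2\rho/r$ for the Gaussian tail imply
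  \[
    \frac{2\rho}{3r^2}\le q\le\frac{4\rho}{r^2}\qquad(r\ge1).
  \]
  Now integrate \eqref{eq:calibration}.  There are $2m$ points with $r=1$, and at
  each of them $|r_s|=1+\cO(\eta^2)$.  The ends of the curve, if there are any,
  contribute nothing.  So the first term gives $2mG(1)+\cO(\eta^2)$.  The second
  gives a number between $\frac23I$ and $4I$.  The absolute value of the third is
  at most
  \[
    \int_{r\ge1}\frac{2\rho\,\|\vphi\|\sin\psi}{r}\,ds
    \le2\eps\sqrt I\le\tfrac13I+3\eps^2 .
  \]
  Adding \eqref{eq:inner} completes the proof.
\end{proof}

The main contribution to $I$ comes from the tips.  For the solitons in
\cite[\S7]{Zoo}, a distant tip is a small Grim Reaper along which the tangent
reverses its direction.  We do not have such precise information, but the
one-sided inequality \eqref{eq:turning} can take its place.

\begin{lemma}\label{lem:I}
  If $0<\eta\le\eta_0$, then $I\le C\eta/\log^2\eta$.
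\end{lemma}
\begin{proof}
  Let $R^2=2|\log\eta|$, so that $R\ge4$ and $e^{R^2/4}=\eta^{-1/2}$.  By
  \eqref{eq:moments},
  \[
    \int_{1\le r\le R}\frac{\rho\sin^2\psi}{r^2}\,ds
    =\int_{1\le r\le R}\frac{v^2}{r^4\rho}\,ds\le C\eta^{3/2}.
  \]
  For the rest of the curve choose a smooth $w(r)\ge0$ with $w=0$ for
  $r\le R/2$ and $w=r^{-4}$ for $r\ge R$, such that $w\le16R^{-4}$ and
  $|w'|\le Cr^{-5}$.  Multiply \eqref{eq:turning} by $vw$ and integrate by parts.
  There are no boundary terms, since $vw\to0$ along any end.  Using
  $0\le\psi\le\pi$ we get
  \begin{align*}
    \frac14\int_{r\ge R}\frac{\rho\sin^2\psi}{r^2}\,ds
    &\le\pi\int\bigl(|v_s|\,w+v\,|w'|\bigr)ds+\int vw\,\|\vphi\|\,ds\\
    &\le\frac C{R^4}\int r\rho\,\|\vphi\|\,ds+C\eta\int_{r\ge R/2}r^{-5}ds
    \le\frac{C\eta}{R^4},
  \end{align*}
  by \eqref{eq:variation} and \eqref{eq:moments}.  Since $R^4=4\log^2\eta$, the
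  lemma follows.
\end{proof}

\section{Closed curves}
\label{sec:closed}

\subsection{An obstruction to closing up}
To use \S\ref{sec:small-momentum} we must bound $\eta$ in terms of $\eps$.  This
is impossible near a closed shrinker, where $\eps$ is small and $v$ is not.  The
next lemma says that there is no other exception.

\begin{lemma}\label{lem:dichotomy}
  There are $K\ge1$ and $v_*>0$ such that every curve satisfies one of the
  following:
  \begin{itemize}
  \item[(a)] $v\le K\eps$ everywhere;
  \item[(b)] the curve is closed, and $v\ge v_*$ everywhere.
  \end{itemize}
\end{lemma}
\begin{proof}
  Let $K=10C_1$.  If the curve is not closed, then $\vV\to0$ along its ends, and
  (a) follows from \eqref{eq:variation}.  So let the curve be closed with
  $\max v>K\eps$.  Then $\eta=\max v$.  After a rotation we may assume that
  $\vV=\eta\,\ve_1\wedge\ve_2$ at some point, and \eqref{eq:variation} gives
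  \begin{equation}
    \|\vV-\eta\,\ve_1\wedge\ve_2\|\le\tfrac1{10}\eta
    \label{eq:V-constant}
  \end{equation}
  everywhere.  In particular $v\ge\frac9{10}\eta$.  It remains to show that
  $\eta$ cannot be arbitrarily small.  Suppose that it is small.

  From $r\rho\ge v\ge\frac9{10}\eta$ we get $r^2\le C|\log\eta|$ and
  $\rho^{-1}\le Cr/\eta$.  With \eqref{eq:length} this gives
  \begin{equation}
    \int\|\vphi\|\,ds\le\eps\Bigl(\int\rho^{-1}ds\Bigr)^{1/2}
    \le C\bigl(\eta\,|\log\eta|\bigr)^{1/2}\le1 .
    \label{eq:phi-L1}
  \end{equation}

  Let $z=x_1+ix_2$ be the projection of the curve onto the
  $\ve_1\ve_2$-plane.  The $\ve_1\wedge\ve_2$ component of $\vV$ is
  $V_{12}=\rho\operatorname{Im}(\bar zz_s)$, and $V_{12}\ge\frac9{10}v$ by
  \eqref{eq:V-constant}.  In $\vC\wedge\vT$ we may replace $\vT$ by its component
  perpendicular to $\vC$, which has length $\sin\psi$.  This shows that
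  $V_{12}\le v|z|/r$, and hence that $|z|\ge\frac9{10}r>0$.  The polar angle
  $\theta=\arg z$ has derivative $V_{12}/(\rho|z|^2)$, so
  \begin{equation}
    \frac{\sin\psi}{2r}\le\theta_s\le\frac{2\sin\psi}{r}.
    \label{eq:theta}
  \end{equation}

  The total change of $\theta$ along the curve is a multiple of $2\pi$.  By
  Lemma~\ref{lem:passages}, the two points at which a passage crosses the unit
  sphere are antipodal up to an error $\cO(\eta)$.  Between them $\theta$ changes
  by an odd multiple of $\pi$, up to $\cO(\eta)$.  Therefore
  \begin{equation}
    \Theta:=\int_{r\ge1}\theta_s\,ds
    \quad\text{satisfies}\quad \dist(\Theta,\pi\Z)\le C\eta .
    \label{eq:quantized}
  \end{equation}

  We now estimate $\Theta$ from both sides.  Fenchel's theorem,
  \eqref{eq:psi-def} and \eqref{eq:phi-L1} give
  \[
    2\pi\le\int\|\vT_s\|\,ds\le1+C\eta+\frac12\int_{r\ge1}r\sin\psi\,ds .
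  \]
  Since $r^2\le C|\log\eta|$, \eqref{eq:theta} implies
  $\Theta\ge c/|\log\eta|$.  In the other direction, the set $\{r\ge2\}$ is either
  the whole curve or a union of $m$ arcs.  Integrating \eqref{eq:turning} over it
  we find
  \[
    \int_{r\ge2}r\sin\psi\,ds\le4(\pi m+1)\le C .
  \]
  With $R^2=2|\log\eta|$ this leads to
  \[
    \Theta\le2\int_{1\le r\le R}\frac{v}{r^2\rho}\,ds
    +\frac2{R^2}\int_{r\ge R}r\sin\psi\,ds
    \le C\eta^{1/2}+\frac C{|\log\eta|}.
  \]
  Thus $\Theta$ is comparable to $1/|\log\eta|$.  For small $\eta$ this
  contradicts \eqref{eq:quantized}.
\end{proof}

\subsection{Curves whose angular momentum is bounded from below}
In case (b) we have $r\rho\ge v_*$, so the curve lies in a fixed compact annulus
$\cK$ that does not contain the origin.  If also $\eps\le1$, then
\begin{equation}
  \int\|\vT_s\|^2ds\le C,\qquad c\le\text{length}\le C,
  \label{eq:compact}
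\end{equation}
where the lower bound follows from the first inequality and Fenchel's theorem.
The next lemma is a version of the inequality used in \cite{Simon, Schulze}.
For curves it reduces to finite dimensions by the classical device of broken
geodesics.

\begin{lemma}\label{lem:compact-case}
  There are a finite set $\cF_0\subset\R$ and a $\vartheta>0$ such that in case
  {\rm(b)} one has $\dist(F,\cF_0)\le C\eps^{1+\vartheta}$, provided $\eps$ is
  small enough.
\end{lemma}
\begin{proof}
  The number $F$ is the length of the curve in the real analytic metric
  $g=e^{-\|\vx\|^2/2}\|d\vx\|^2$.  Its total geodesic curvature in this metric is
  $\int\|\vphi\|\,ds\le C\eps$.  Let $\delta_2>0$ be much smaller than the
  convexity radius of $g$ on $\cK$.  By \eqref{eq:compact} we can fix $N$ and
  $\delta_1>0$ so that $2\delta_1\le F/N\le\delta_2$ for all our curves.

  Divide the curve into $N$ arcs of equal $g$-length by points $p_i$,
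  $i\in\Z/N\Z$.  By Gronwall's inequality each arc is $\cO(\eps)$ close in $C^1$
  to the geodesic with the same initial data.  It is therefore also $\cO(\eps)$
  close in $C^1$ to the short geodesic joining its endpoints.  For small $\eps$
  the point $p=(p_i)$ lies in the compact set
  \[
    \cP=\{p\in\cK^N:\ \delta_1\le d_g(p_i,p_{i+1})\le\delta_2\text{ for all }i\},
  \]
  near which $\cL(p)=\sum_id_g(p_i,p_{i+1})$ is real analytic.  The gradient of
  $\cL$ with respect to $p_i$ is the difference of the unit tangents of the two
  geodesics that meet at $p_i$.  Moreover, geodesics are critical points of
  length among arcs with fixed endpoints.  Hence
  \[
    \|\nabla\cL(p)\|\le C\eps,\qquad |F-\cL(p)|\le C\eps^2 .
  \]

  By \L ojasiewicz's inequality \cite{Loj}, every critical point $p^*$ of an
  analytic function $\cL$ has a neighborhood on which
  $|\cL-\cL(p^*)|\le C\|\nabla\cL\|^{1+\vartheta}$ for some $\vartheta\in(0,1]$.
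  Finitely many of these neighborhoods cover the critical points in $\cP$, and on
  the rest of $\cP$ the gradient is bounded away from zero.  We let $\cF_0$
  consist of the corresponding critical values, and take the smallest
  $\vartheta$.
\end{proof}

\subsection{Limits of almost shrinking curves}
The two cases of Lemma~\ref{lem:dichotomy} correspond to the two kinds of limit
described in the introduction.

\begin{lemma}\label{lem:limits}
  Consider a sequence of curves with $\eps\to0$.  If they all satisfy {\rm(a)},
  then the length measures of a subsequence converge to a finite, possibly empty,
  sum of lines through the origin.  If they all satisfy {\rm(b)}, then a
  subsequence converges to a closed shrinker.
\end{lemma}
\begin{proof}
  In case (a) we have $\eta\to0$, and Lemma~\ref{lem:passages} applies for every
  fixed $R$.  In case (b), by \eqref{eq:compact}, a subsequence parametrized with
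  constant speed converges in $C^1$ and weakly in $H^2$ to a closed curve with
  $\vphi=0$.  On the limit $\vV$ is constant and nonzero.  The limit is therefore
  planar, and is one of the curves classified in \cite{AL}.
\end{proof}

\section{A logarithmic \L ojasiewicz inequality}
\label{sec:loj}

Let $h(\eps)=\eps/\log^2\eps$ and $h(0)=0$.  This function is increasing on
$[0,1)$.

\begin{theorem}\label{thm:loj}
  For any $n$ and $\Lambda$ there are a finite set $\cF\subset\R$ and constants
  $\eps_*\in(0,1)$ and $C$ such that every curve in $\R^n$ that satisfies
  \eqref{eq:length} and $\eps\le\eps_*$ has
  \[
    \dist(F,\cF)\le Ch(\eps).
  \]
\end{theorem}
\begin{proof}
  Let $\cF=\cF_0\cup\{2\sqrt\pi\,m: m\in\Z,\ 0\le m\le\Lambda\}$.  In case (a) of
  Lemma~\ref{lem:dichotomy} we have $\eta\le K\eps$, and we apply
  Lemmas~\ref{lem:F-and-I} and \ref{lem:I}.  In case (b) we apply
  Lemma~\ref{lem:compact-case}.
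\end{proof}

A single long petal of an Abresch--Langer curve shows that $h$ cannot be
replaced by any function that is $o(h)$, whichever finite set $\cF$ one takes.

\begin{lemma}\label{lem:sharp}
  There are plane curves, defined for small $a>0$ and satisfying
  \eqref{eq:length} with a fixed $\Lambda$, for which $\eps\le Ca$ and
  $ch(a)\le F-4\sqrt\pi\le Ch(a)$.
\end{lemma}
\begin{proof}
  Take the plane shrinker with $v\equiv a$.  Along it $r$ oscillates between the
  two roots of $r\rho=a$, and the larger root satisfies
  $r_+^2\le C|\log a|$.  Each component of $\{r<3\}$ is the graph, over a line
  through the origin, of a function whose $C^2$ norm is $\cO(a)$.  Keep two
  consecutive components and the arc between them.  On the two free halves, cut
  off the graph function between distance $1$ and distance $2$ from the origin,
  and continue the curve along the two lines.  The new curve has $m=2$,
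  $\eps=\cO(a)$, and $a\le\eta\le Ca$.

  On the connecting arc $r$ has only one critical point, and
  $\int_{r\ge2}\sin\psi\,ds\le2\pi$ by \eqref{eq:turning}.  Since
  $1\le|r_s|+\sin\psi$, \eqref{eq:length} holds with a fixed $\Lambda$.  Along the
  same arc $\psi$ grows from $\cO(a)$ to $\pi-\cO(a)$, while
  $\psi_s\le\frac12r\sin\psi$.  Integrating over this arc only, we get
  \[
    I\ge\int\frac{a\sin\psi}{r^3}\,ds\ge\frac{2a}{r_+^4}\int\psi_s\,ds\ge ch(a).
  \]
  Now apply Lemmas~\ref{lem:F-and-I} and \ref{lem:I}.
\end{proof}

\section{Uniqueness of tangent flows}
\label{sec:uniqueness}

\subsection{Singularities of closed curves}
We consider the slightly more general equation
\begin{equation}
  \vc_t=\vc_{ss}+\vb,\qquad \vb\perp\vc_s,\qquad \|\vb\|\le B .
  \label{eq:forced}
\end{equation}
Curve Shortening in a compact Riemannian manifold takes this form once the
manifold is isometrically embedded in some $\R^n$.  The term $\vb$ then comes
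from the second fundamental form of the embedding.  We write $\mu_\tau$, $F(\tau)$
and $\eps(\tau)$ for the length measure, counted with multiplicity, and the
quantities of \S\ref{sec:momentum} belonging to the rescaled curve
\eqref{eq:rescaled}.  From now on constants may depend on the solution.

\begin{theorem}\label{thm:uniqueness}
  Let $\vc:\Sph^1\times[0,T)\to\R^n$ be a smooth family of immersions that solves
  \eqref{eq:forced}, with $T<\infty$, and let $\vx_0\in\R^n$.  Then $\mu_\tau$
  converges as $\tau\to\infty$ to a measure $\mu_\infty$, which is either a closed
  shrinker or a finite, possibly empty, sum of lines through the origin.  For
  large $\tau$ and all $f\in C^1(\R^n)$ with finite $C^1$ norm one has
  \begin{equation}
    \int_\tau^\infty\eps\,d\tau'\le\frac C{\log\tau},\qquad
    \Bigl|\int f\rho\,d\mu_\tau-\int f\rho\,d\mu_\infty\Bigr|
    \le\frac{C\|f\|_{C^1}}{\log\tau}.
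    \label{eq:rate}
  \end{equation}
\end{theorem}

The parabolic dilation of the solution by a factor $\lambda$ about $(\vx_0,T)$
is, at time $t<0$, the curve $\sqrt{-t}\;\vC(\cdot,\log(\lambda^2/|t|))$.  So the
theorem says that these dilations have a limit as $\lambda\to\infty$, without
passing to a subsequence.  The way we integrate the inequality of
Theorem~\ref{thm:loj} goes back to \L ojasiewicz, and for functions other than
powers to Kurdyka \cite{Kurdyka}.

\begin{proof}
  Let $J(t)$ be the integral over $\vc(\cdot,t)$ of a backward heat kernel
  \[
    \bigl(4\pi(t_1-t)\bigr)^{-1/2}e^{-\|\vx-\vx_1\|^2/4(t_1-t)}.
  \]
  Huisken's computation \cite{Huisken} gives $J'\le\frac14B^2J$.  For a closed
  immersed initial curve, $J(0)$ is bounded independently of $\vx_1$ and $t_1>0$.
  Choosing $t_1=t+R^2$ we see that the length of $\vc(\cdot,t)$ in any ball of
  radius $R$ is at most $\Lambda R$, for a fixed $\Lambda$.  This bound is scale
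  invariant, so all rescaled curves satisfy \eqref{eq:length}.

  The rescaled curves have normal velocity $\vphi+e^{-\tau/2}\vb$.  Therefore
  \begin{equation}
    \frac d{d\tau}\int f\rho\,d\mu_\tau
    =\int\bigl\langle\nabla f-f\vphi,\;\vphi+e^{-\tau/2}\vb\bigr\rangle\rho\,ds .
    \label{eq:first-variation}
  \end{equation}
  Put $\delta^2=\eps^2+e^{-\tau}$.  Taking $f=1$ and recalling that $F$ is
  bounded, we find an $A>0$ with
  \[
    \frac d{d\tau}\bigl(F+Ae^{-\tau}\bigr)\le-\tfrac12\delta^2 .
  \]
  Hence $F$ has a limit $F_\infty$, and $E=F+Ae^{-\tau}-F_\infty$ is positive and
  decreases to zero.  Since $\int^\infty\delta^2d\tau<\infty$, we have $\eps\to0$
  along a sequence of times, and Theorem~\ref{thm:loj} shows that
  $F_\infty\in\cF$.  For large $\tau$ it is the point of $\cF$ nearest to
  $F(\tau)$.

  We claim that for large $\tau$
  \begin{equation}
    \delta\ge cE\log^2E .
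    \label{eq:KL}
  \end{equation}
  This is clear if $\delta\ge\sqrt E$.  If $\delta<\sqrt E$, then
  $\eps\le\delta\le\eps_*$ and $|\log\delta|\ge\frac12|\log E|$, so that
  \[
    E\le Ch(\eps)+A\delta^2\le Ch(\delta)\le\frac{4C\delta}{\log^2E}.
  \]

  From \eqref{eq:KL} we get
  \[
    \frac d{d\tau}\,\frac1{|\log E|}=\frac{E'}{E\log^2E}
    \le-\frac{\delta^2}{2E\log^2E}\le-\frac c2\,\delta .
  \]
  We also get $E'\le-cE^2$, and hence $E\le C/\tau$.  Together these give
  \[
    \int_\tau^\infty\delta\,d\tau'\le\frac C{|\log E(\tau)|}\le\frac C{\log\tau},
    \qquad
    \int_\tau^\infty\delta^2\,d\tau'\le\frac C\tau .
  \]
  The right hand side of \eqref{eq:first-variation} is bounded by
  $C\|f\|_{C^1}(\delta+\delta^2)$.  The measures $\rho\mu_\tau$ are tight by
  \eqref{eq:moments}, so they converge, and \eqref{eq:rate} holds.  To identify
  $\mu_\infty$ we apply Lemma~\ref{lem:limits} to a sequence of times with
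  $\eps\to0$.
\end{proof}

\subsection{Ancient solutions}
Let $\vc$ be a smooth solution of \eqref{eq:CS} on $M\times(-\infty,0)$, where
$M$ is $\Sph^1$ or $\R$.  We assume that $\vc$ is proper on $M\times[t_1,t_2]$ for
all $t_1<t_2<0$.  We also assume that it has \emph{finite entropy}, which means
that the length of $\vc(\cdot,t)$ in any ball of radius $R$ is at most
$\Lambda R$, for one constant $\Lambda$.  Define $\mu_\tau$ by
\eqref{eq:rescaled} with $T=0$ and $\vx_0=0$.

\begin{theorem}\label{thm:ancient}
  As $\tau\to-\infty$ the measures $\mu_\tau$ converge to a closed shrinker or to
  a finite sum of lines through the origin.  In the second case the integrals
  $\int f\rho\,d\mu_\tau$ converge at an exponential rate in $\tau$, for every
  $f$ with finite $C^1$ norm.
\end{theorem}
\begin{proof}
  The identity \eqref{eq:first-variation}, with $\vb=0$, holds for compactly
  supported $f$.  Applying it to squares of cutoff functions, and absorbing the
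  gradient term, shows that $\eps^2$ is locally integrable in $\tau$.  The
  identity then extends, in integrated form, to all $f$ with finite $C^1$ norm.
  In particular $F$ is locally absolutely continuous with $F'=-\eps^2$.  Being
  bounded, it has a limit $F_{-\infty}>0$, and as before $F_{-\infty}\in\cF$.

  Let $E=F_{-\infty}-F\ge0$, so that $E'=\eps^2$.  If $E(\tau_0)=0$ for some
  $\tau_0$, then $\mu_\tau$ is constant for $\tau\le\tau_0$.  Otherwise, the proof
  of \eqref{eq:KL} gives $\eps\ge cE\log^2E$ for almost all sufficiently negative
  $\tau$.  Hence $(1/|\log E|)'\ge c\eps$, and $\eps$ is integrable near
  $-\infty$.  In either case convergence follows from
  \eqref{eq:first-variation}, and Lemma~\ref{lem:limits} identifies the limit.

  Suppose that the limit is a sum of lines and that $E>0$.  For very negative
  $\tau$ the curves are not contained in $\cK$, so they satisfy (a).  When $\eps$
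  is small, Lemmas~\ref{lem:F-and-I} and \ref{lem:I} show that
  $2\sqrt\pi\,m$ is close to $F$, and therefore equal to $F_{-\infty}$.  The lower
  bound in Lemma~\ref{lem:F-and-I} then gives $E\le C\eps^2$.  The same inequality
  is trivial when $\eps$ is not small.  Thus
  $(\sqrt E)'\ge c\eps\ge c'\sqrt E$, so that $E$ and
  $\int_{-\infty}^\tau\eps\,d\tau'$ decay exponentially.
\end{proof}

\section{The slowest Type II singularity}
\label{sec:type-II}

Since $\eps$ is integrable, it is at most $1/\tau$ at arbitrarily late times.  If
the tangent flow consists of lines, then at those times $v=\cO(1/\tau)$, and the
tips, where $v=r\rho$, must lie at distance about $2\sqrt{\log\tau}$ or more.  To
reach the origin by time $T$ they have to move fast.  In this section we make
this argument precise.

\begin{theorem}\label{thm:gap}
  Let $\vc$ be a closed solution of \eqref{eq:CS} in $\R^n$ with maximal time
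  $T$, and let $k(t)=\max\|\vc_{ss}(\cdot,t)\|$.  Then either $(T-t)k(t)^2$ is
  bounded, or \eqref{eq:gap} holds.
\end{theorem}
\begin{proof}
  The solution stays in a bounded set, and $k$ is unbounded.  Hence there is an
  $\vx_0$ such that the curvature is unbounded in every neighborhood of
  $(\vx_0,T)$.  Let $\mu_\infty$ be the limit given by
  Theorem~\ref{thm:uniqueness} at this point.

  \textbf{Case 1: $\mu_\infty$ is a closed shrinker.}  Let $\gamma>0$ be small.
  Since $\eps^2$ is integrable, for every large $\tau$ we can choose
  $\tau'\in[\tau-2\gamma,\tau-\gamma]$ so that $\eps(\tau')\to0$ as
  $\tau\to\infty$.  By Lemma~\ref{lem:limits} the curves at these times eventually
  satisfy (b), and hence \eqref{eq:compact}, with constants independent of
  $\gamma$.

  Dilate the solution so that $T-t=1$ at the time corresponding to $\tau'$.  The
  time corresponding to $\tau$ is then later by an amount between $\gamma/2$ and
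  $2\gamma$.  Let $\kappa=\vc_{ss}$, and put $Y=\int\|\kappa\|^2ds$ and
  $Z=\int\|\nabla_s^\perp\kappa\|^2ds$.  The evolution equation
  \[
    \partial_t\|\kappa\|^2
    =\partial_s^2\|\kappa\|^2-2\|\nabla_s^\perp\kappa\|^2+2\|\kappa\|^4
  \]
  gives $Y'\le-2Z+k^2Y$ and $(k^2)'\le2k^4$.  By Fenchel's theorem the length is
  at least $4\pi^2/Y$, so $k^2\le Y^2/4\pi^2+2\sqrt{YZ}$.  It follows that
  $Y'\le-Z+CY^3$.  If $\gamma$ is small enough, then $Y$, $\int Z\,dt$ and
  $\int k^2dt$ stay bounded on our time interval.  At some time in the interval
  we thus have $k^2\le C/\gamma$, and $(k^2)'\le2k^4$ carries this bound to the
  end of the interval, up to the factor $\exp(2\int k^2dt)$.  So $(T-t)k^2$ is
  bounded.

  \textbf{Case 2: $\mu_\infty$ is a sum of lines.}  Suppose that \eqref{eq:gap}
  fails.  Then there are $a<b<1$ such that
  $k\le ae^{\tau/2}\sqrt{\log\tau}$ for large $\tau$.  By \eqref{eq:rate} we can
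  choose $\tau_j\to\infty$ with $\eps(\tau_j)\le1/\tau_j$.  By
  Lemma~\ref{lem:limits} the corresponding curves eventually satisfy (a), so that
  $\eta\le K/\tau_j$.  For $R_j=2b\sqrt{\log\tau_j}$ we have
  \[
    \eta R_je^{R_j^2/4}\le KR_j\tau_j^{b^2-1}\to0 .
  \]
  By Lemma~\ref{lem:passages}, the part of $\vC(\cdot,\tau_j)$ in the ball of
  radius $R_j$ consists of at most $\Lambda$ arcs, and on each of them the tangent
  is constant up to $o(1)$.

  Translate and dilate the solution so that $(\vx_0,T)$ becomes $(0,0)$ and
  $\vC(\cdot,\tau_j)$ becomes the curve at time $-1$.  During $[-1,0)$ each point
  of the curve travels a distance at most
  \[
    ae^{\tau_j/2}\int_{\tau_j}^\infty e^{-\tau/2}\sqrt{\log\tau}\,d\tau
    =\bigl(2a+o(1)\bigr)\sqrt{\log\tau_j}.
  \]
  Points that do not belong to our open arcs at time $-1$ therefore never enter
  the ball of radius $D_j=(b-a)\sqrt{\log\tau_j}$.  In this ball the solution is
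  the union of the evolutions of the arcs, and each of these is a proper flow
  without boundary.

  Consider one of them.  Its integral of a backward heat kernel, multiplied by
  the cutoff
  \[
    \chi=\Bigl(1-\frac{\|\vx\|^2+2(t+1)}{D_j^2}\Bigr)_+^3,
  \]
  is nonincreasing, by the localized monotonicity formula \cite{Ecker}.  At time
  $-1$ this integral is at most $1+o(1)$ for every center and scale, because the
  arc is a graph over a line with slope $o(1)$.  Also $\chi\ge1-o(1)$ on
  $B_2\times[-1,0)$.  Hence all Gaussian density ratios of this flow in
  $B_2\times(-\frac12,0)$ are at most $1+o(1)$.  White's local regularity theorem
  \cite{White} states that a smooth proper flow whose density ratios in such a
  region are at most $1+\delta(n)$ has bounded curvature in
  $B_1\times(-\frac14,0)$.  For one large $j$ we apply it to each of the arcs.  We
  conclude that the curvature of $\vc$ is bounded near $(\vx_0,T)$, contrary to
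  the choice of $\vx_0$.
\end{proof}

\end{document}
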